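\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{The Kirszbraun Problem for Operator-Valued Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{Kirszbraun}, M. Kirszbraun settled a basic case of the following question.

\begin{problem}[The Lipschitz Extension Problem]\label{prob1}
Let $Y$ be a Banach space. Suppose we are given a subset $E$ of the real Hilbert space $\ell_2$ and a Lipschitz map $f:E\to Y$. Must $f$ extend to a Lipschitz map $F:\ell_2\to Y$?
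\end{problem}

When $Y$ is a Hilbert space, Kirszbraun's theorem provides an extension with the same Lipschitz constant. McShane's formula \cite{McShane} does the same for $Y=\ell_\infty$. K. Ball \cite{Ball} gave a positive answer for all $2$-uniformly convex spaces, which include $\ell_p$ and the Schatten classes $S_p$ for $1<p\le 2$. The case $Y=\ell_1$ was recently settled, also positively, in \cite{OpenAI}.

For general $Y$ the answer is negative; see Lindenstrauss \cite{Lindenstrauss} and Johnson-Lindenstrauss-Schechtman \cite{JLS}. A. Naor \cite{Naor1} showed that it is negative for $Y=\ell_p$ with $2<p<\infty$. It is therefore negative for the corresponding classes $S_p$, which contain $\ell_p$ as a complemented subspace.

None of these results decides the case of the operator norm. Let $B(H)$ and $K(H)$ denote the bounded and the compact operators on a separable, infinite-dimensional, complex Hilbert space $H$. The rows and columns of an operator lie in a Hilbert space, and its diagonal lies in $\ell_\infty$, so each of these pieces can be extended separately. This leads to

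\begin{problem}[The Operator-Valued Kirszbraun Problem]\label{prob2}
Does Problem \ref{prob1} have a positive answer for $Y=B(H)$? For which von Neumann algebras $Y$ does it have a positive answer?
\end{problem}

To our knowledge, Problem \ref{prob2} has remained open. The closest work we know is that of M. Rieffel \cite{Rieffel}, who found the optimal extension constants for maps into self-adjoint matrices when the domain may be an arbitrary compact metric space. Those constants grow with the size of the matrices. However, for arbitrary domains the constants for Euclidean targets grow as well, so this gives no obstruction to a theorem of Kirszbraun type.

We will solve Problem \ref{prob2} by studying a quantitative version of it. To state that version, we need some notation.

A \underline{modulus} is a continuous, concave, strictly increasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. For a $Y$-valued map $f$ on a subset of a Hilbert space $X$, we set
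\[
[f]_\omega=\sup_{x\ne y}\frac{\|f(x)-f(y)\|}{\omega(|x-y|)}.
\]
Given $E\subset X$, let $\e_\omega(X,E;Y)$ be the infimum of all $K\ge1$ such that every $f:E\to Y$ with $[f]_\omega<\infty$ has an extension $F:X\to Y$ with $[F]_\omega\le K[f]_\omega$. In the Lipschitz case $\omega(t)=t$ we drop the subscript, and we put
\[
\e(X;Y)=\sup_{E\subset X}\e(X,E;Y).
\]
We write $\M_{M,N}$ for the complex $M\times N$ matrices with the operator norm, and $\M_N$ for $\M_{N,N}$.

\begin{problem}[The Quantitative Problem]\label{prob3}
For matrix-valued maps, how do the extension constants depend on the size of the matrices and on the dimension of the domain?
\end{problem}

On $\M_{M,N}$, the operator norm and the Hilbert-Schmidt norm differ by a factor of at most $\sqrt N$. Kirszbraun's theorem thus gives $\e(\ell_2;\M_{M,N})\le\sqrt N$. Our first result shows that a power of $N$ is unavoidable.

\begin{thm}\label{thm1}
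There is an absolute constant $c>0$ such that, for all $M\ge N\ge1$,
\[
c\,\min\left\{\Big(\frac{N}{\log 2N}\Big)^{1/2},\ \Big(\frac{\sqrt{MN}}{\log 2N}\Big)^{1/3}\right\}\le \e(\ell_2;\M_{M,N})\le\sqrt N .
\]
\end{thm}

For $M\ge N^2$, this determines the constant up to a factor of order $\sqrt{\log 2N}$. For square matrices, it gives $\e(\ell_2;\M_N)\ge c(N/\log 2N)^{1/3}$.

We turn to the dimension of the domain. Lee and Naor \cite{LeeNaor} proved that $\e(\R^n;Y)\le C\sqrt n$ for every Banach space $Y$. Mendel and Naor \cite{MendelNaor}, building on work of N. Kalton \cite{Kalton}, constructed spaces $Y$ with $\e(\R^n;Y)\ge cn^{1/4}$. We will see that $\M_n$ is such a space, and that every net in $\R^n$ witnesses this.

Here, $E\subset X$ is an \underline{$r$-net} if distinct points of $E$ are at distance at least $r$, and each point of $X$ is at distance at most $r$ from some point of $E$.

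Given $\omega$, $n$ and $r>0$, there is a unique $\lambda\in[r/\sqrt n,r]$ with $\omega(\lambda)\,\omega(\lambda\sqrt n)=\omega(r)^2$. We define
\begin{equation}\label{Lambda}
\Lambda=\Lambda_\omega(n,r)=\frac{\omega(r)}{\omega(\lambda)}=\frac{\omega(\lambda\sqrt n)}{\omega(r)}.
\end{equation}
If $\omega(t)=t^\alpha$ with $0<\alpha\le1$, then $\Lambda=n^{\alpha/4}$.

\begin{thm}\label{thm2}
There is an absolute constant $c>0$ with the following property. Let $\omega$ be a modulus, let $E$ be an $r$-net in $\R^n$, and let $Y$ be $\M_n$, $K(H)$ or $B(H)$. Then
\[
c\,\Lambda_\omega(n,r)\le \e_\omega(\R^n,E;Y)\le 8\,\Lambda_\omega(n,r).
\]
The upper bound holds for every Banach space $Y$.
\end{thm}

Thus, for extension from nets, the operator norm is as bad as any norm, up to an absolute factor. The exact order is $n^{1/4}$ for Lipschitz maps and $n^{\alpha/4}$ for $\alpha$-H\"older maps. In particular, no H\"older exponent admits a dimension-free extension theorem.

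In infinite dimensions, even uniform continuity is lost. Recall that a $C^*$-algebra is \underline{subhomogeneous} if the dimensions of its irreducible representations have a finite upper bound.

\begin{thm}\label{thm3}
Let $\A$ be a $C^*$-algebra that is not subhomogeneous, and let $E$ be a $1$-net in $\ell_2$. Then there is a Lipschitz map $f:E\to\A$ such that
\[
\sup_{x\in E}\|F(x)-f(x)\|=\infty
\]
for every uniformly continuous map $F:\ell_2\to\A^{**}$.
\end{thm}

Taking $\A=K(H)$, we obtain a Lipschitz map into the compact operators that has no uniformly continuous extension into $B(H)$. Naor \cite{Naor2}, answering a question of C. Rosendal, first showed that a Lipschitz map on a net in a Banach space can fail to have a uniformly continuous extension. His spaces are built for that purpose. Theorem \ref{thm3} exhibits the phenomenon for the classical pair $(\ell_2,B(H))$.

The complete answer to Problem \ref{prob2} follows.

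\begin{thm}\label{thm4}
For a von Neumann algebra $\mathcal M$, the following are equivalent.
\begin{enumerate}
\item[(i)] Every Lipschitz map from a subset of $\ell_2$ into $\mathcal M$ has a uniformly continuous extension to $\ell_2$.
\item[(ii)] Every Lipschitz map from a subset of any metric space into $\mathcal M$ has a Lipschitz extension to the whole space.
\item[(iii)] $\mathcal M$ is subhomogeneous.
\end{enumerate}
\end{thm}

Let us explain the idea behind the lower bounds. A map into $\R^k$ can be extended with control of its Euclidean Lipschitz constant, and it can be extended with control of the Lipschitz constant of each coordinate. In general one cannot achieve both at once. We encode the two constraints in a single operator norm, by sending $a\in\R^k$ to $\sum a_iA_i$, where the $A_i$ are random matrices of small rank.

Norms that combine an $\ell_2$ term with an $\ell_p$ term go back to H. Rosenthal \cite{Rosenthal}. For $p=\infty$ they arise from sums of free random variables; see Junge \cite{Junge}. Lemma \ref{lem-gauss} below is an elementary matrix counterpart of that fact. The plan of restricting a map to a net, and then playing the error of approximation against the behavior of an extension at small scales, is classical; compare \cite{JLS,Naor1,MendelNaor}.

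We do not resolve Problem \ref{prob3} in full. For arbitrary sets, the exponent of $N$ in $\e(\ell_2;\M_N)$ is located here only between $1/3$ and $1/2$, and the exponent of $n$ in $\e(\R^n;B(H))$ only between $1/4$ and $1/2$.

\section{Notation and Definitions}\label{sec-notation}

The letters $c,C,C_1,\ldots$ denote positive absolute constants; $c$ and $C$ may change from one occurrence to the next. For $a\in\R^k$, we write $|a|$, $\|a\|_1$ and $\|a\|_\infty$ for the Euclidean, $\ell_1$ and $\ell_\infty$ norms. We put $s_+=\max\{s,0\}$.

For $A,T\in\M_{M,N}$, let $\langle A,T\rangle=\operatorname{Re}\operatorname{tr}(A^*T)$ and $\|A\|_{\HS}=\langle A,A\rangle^{1/2}$. The singular value decomposition gives
\begin{equation}\label{norms}
\|T\|\le\|T\|_{\HS}\le\sqrt N\,\|T\|,\qquad
|\langle A,T\rangle|\le\sqrt{\operatorname{rank}A}\;\|A\|_{\HS}\|T\|.
\end{equation}
The operator norm of a real matrix may be computed with real vectors.

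Every modulus $\omega$ is subadditive, and $\omega(t)/t$ is nonincreasing. In particular,
\begin{equation}\label{concave}
\omega(s)\min\{t/s,1\}\le\omega(t)\qquad(s>0,\ t\ge0).
\end{equation}

Two points of $\{-1,1\}^k$ are \underline{neighbors} if they differ in exactly one coordinate. The average over $\varepsilon\in\{-1,1\}^k$ is denoted by $\E_\varepsilon$.

We use two standard facts.

\begin{itemize}
\item The unit sphere of a $d$-dimensional real normed space contains a set of at most $5^d$ points such that every unit vector is within distance $1/2$ of one of them. We call it a \underline{test set}. The supremum of a seminorm on the unit sphere is at most twice its maximum on a test set.

\item A real random variable $\gamma$ is \underline{$b$-subgaussian} if $\E e^{s\gamma}\le e^{s^2b^2/2}$ for all $s\in\R$. In that case $\Prob(|\gamma|>t)\le2e^{-t^2/(2b^2)}$. If $b=1$, then also $\E e^{\gamma^2/4}\le\sqrt2$.
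\end{itemize}

\section{An Inequality on the Discrete Cube}

All our lower bounds rest on the following observation. A linear function on the cube whose coefficients have small rank cannot be approximated well by a function with small increments.

\begin{lem}\label{lem-cube}
Let $A_1,\ldots,A_k\in\M_{M,N}$ have rank at most $q$, and put
\[
S(\varepsilon)=\sum_{i=1}^k\varepsilon_iA_i,\qquad \sigma=\Big(\sum_{i=1}^k\|A_i\|_{\HS}^2\Big)^{1/2}.
\]
Suppose $F:\{-1,1\}^k\to\M_{M,N}$ satisfies $\|F(\varepsilon)-F(\varepsilon')\|\le\eta$ for all neighbors $\varepsilon,\varepsilon'$. Then
\begin{equation}\label{cube}
\sigma\le\sqrt N\,\big(\E_\varepsilon\|S-F\|^2\big)^{1/2}+\tfrac12\sqrt{qk}\;\eta .
\end{equation}
\end{lem}

\begin{proof}
We may assume $\sigma>0$. By orthogonality of the functions $\varepsilon_i$,
\[
\sigma^2=\E_\varepsilon\langle S,S\rangle
=\E_\varepsilon\langle S,S-F\rangle+\sum_{i=1}^k\big\langle A_i,\E_\varepsilon[\varepsilon_iF]\big\rangle .
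\]
By Cauchy-Schwarz and \eqref{norms}, the first term on the right is at most
\[
\sigma\sqrt N\,\big(\E_\varepsilon\|S-F\|^2\big)^{1/2}.
\]
Pairing each $\varepsilon$ with its neighbor in the $i$-th direction, we see that $\|\E_\varepsilon[\varepsilon_iF]\|\le\eta/2$. Hence, by \eqref{norms}, the second term is at most
\[
\frac\eta2\sqrt q\sum_{i=1}^k\|A_i\|_{\HS}\le\frac\eta2\sqrt{qk}\;\sigma .
\]
Dividing by $\sigma$, we obtain \eqref{cube}.
\end{proof}

\section{Extension from Arbitrary Sets}

This section is devoted to Theorem \ref{thm1}. The upper bound was explained in the introduction. For the lower bound, we use matrices of rank one.

\begin{lem}\label{lem-rankone}
Let $M\ge N$ and $k\ge N$, and put $\tau=4\log 2k$. There are unit vectors $u_1,\ldots,u_k\in\R^M$ and $v_1,\ldots,v_k\in\R^N$ such that the matrices $A_i=u_iv_i^{T}$ satisfy
\begin{equation}\label{r1}
\Big\|\sum_i a_iA_i\Big\|^2\le C\Big(\|a\|_\infty+\frac{\tau\|a\|_1}{M}\Big)\Big(\|a\|_\infty+\frac{\tau\|a\|_1}{N}\Big)
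\end{equation}
for all $a\in\R^k$, and
\begin{equation}\label{r2}
\E_\varepsilon\Big\|\sum_i\varepsilon_iA_i\Big\|^4\le C\,(k/N)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $d\ge1$, and let $w_1,\ldots,w_k$ be independent and uniformly distributed on $\{\pm d^{-1/2}\}^d$. For a fixed unit vector $x\in\R^d$, the variables $\gamma_i=\sqrt d\,\langle w_i,x\rangle$ are independent and $1$-subgaussian. Therefore
\[
\E\, e^{(\gamma_i^2-\tau)_+/4}\le1+\sqrt2\,e^{-\tau/4}\le1+1/k,
\]
and Markov's inequality gives
\[
\Prob\Big(\sum_i(\gamma_i^2-\tau)_+>32d\Big)\le e^{1-8d}.
\]
Since $5^de^{1-8d}<0.01$, with probability at least $0.99$ this event occurs for no $x$ in a given test set. Now use $\gamma_i^2\le\tau+(\gamma_i^2-\tau)_+$, and pass from the test set to the sphere. With probability at least $0.99$, we get
\begin{equation}\label{frame1}
\sum_i|a_i|\langle w_i,x\rangle^2\le4\Big(32\|a\|_\infty+\frac{\tau\|a\|_1}{d}\Big)
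\quad\text{for all }a\in\R^k,\ |x|=1 .
\end{equation}
Similarly, $\Prob(\sum_i\gamma_i^2>32k)\le2^{k/2}e^{-8k}$. If $d\le k$, it follows that with probability at least $0.99$,
\begin{equation}\label{frame2}
\sum_i\langle w_i,x\rangle^2\le128\,k/d\quad\text{for all }|x|=1 .
\end{equation}

Fix $v_1,\ldots,v_k$ satisfying \eqref{frame1} and \eqref{frame2} with $d=N$. Let $u_1,\ldots,u_k$ be random as above with $d=M$, and put $b=(128k/N)^{1/2}$. For fixed $\varepsilon$ and unit vectors $x\in\R^N$, $y\in\R^M$, the variable
\[
\sum_i\varepsilon_i\langle v_i,x\rangle\langle u_i,y\rangle
\]
is $(b/\sqrt M)$-subgaussian, by \eqref{frame2}. Using test sets for $x$ and for $y$, we find that for $s\ge3$,
\[
\Prob\Big(\Big\|\sum_i\varepsilon_iA_i\Big\|>4sb\Big)\le2\big(25e^{-s^2/2}\big)^M\le50e^{-s^2/2}.
\]
Thus the expectation over the $u_i$ of the left side of \eqref{r2} is at most $Cb^4$. By Markov's inequality, \eqref{r2} holds with probability at least $1/2$.

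We can therefore fix $u_1,\ldots,u_k$ satisfying both \eqref{r2} and \eqref{frame1} with $d=M$. Finally,
\[
\Big|\sum_ia_i\langle v_i,x\rangle\langle u_i,y\rangle\Big|^2
\le\Big(\sum_i|a_i|\langle u_i,y\rangle^2\Big)\Big(\sum_i|a_i|\langle v_i,x\rangle^2\Big),
\]
so two applications of \eqref{frame1} yield \eqref{r1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $L$ be the integer part of
\[
\min\left\{\Big(\frac{N}{8\log 2N}\Big)^{1/2},\ \Big(\frac{\sqrt{MN}}{8\log 2N}\Big)^{1/3}\right\}.
\]
Extension constants are at least $1$, so it suffices to show that $\e(\ell_2;\M_{M,N})\ge cL$ when $L\ge1$.

Put $k=NL^2$. Then $N\le k\le N^2$, so $\tau=4\log2k\le8\log2N$. Consequently,
\begin{equation}\label{tau}
\frac{\tau}{M}\le\frac{\tau}{N}\le\frac1{L^2},\qquad\frac{\tau}{\sqrt{MN}}\le\frac1{L^3}.
\end{equation}
Take $A_1,\ldots,A_k$ from Lemma \ref{lem-rankone}, and let $S(\varepsilon)=\sum\varepsilon_iA_i$.

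Let $\Psi(\varepsilon)$ be the image of $S(\varepsilon)$ under the radial retraction onto the ball of radius $C_1L$. Then
\[
\|S-\Psi\|=(\|S\|-C_1L)_+\le\frac{\|S\|^2}{C_1L}.
\]
In view of \eqref{r2}, we can choose the absolute constant $C_1$ so that
\begin{equation}\label{trunc}
\big(\E_\varepsilon\|S-\Psi\|^2\big)^{1/2}\le L/2 .
\end{equation}

We claim that
\begin{equation}\label{coarse}
\|\Psi(\varepsilon)-\Psi(\varepsilon')\|\le C_2\Big(1+\frac{|\varepsilon-\varepsilon'|}{L}\Big)
\quad\text{for all }\varepsilon,\varepsilon'\in\{-1,1\}^k .
\end{equation}
To see this, put $a=\varepsilon-\varepsilon'$ and $t=|a|$. Then $\|a\|_\infty\le2$ and $\|a\|_1=t^2/2$. From \eqref{r1} and \eqref{tau},
\[
\|S(\varepsilon)-S(\varepsilon')\|\le C\Big(1+t\sqrt{\frac\tau M}\Big)\Big(1+t\sqrt{\frac\tau N}\Big)
\le C\Big(1+\frac tL+\frac{t^2}{L^3}\Big).
\]
In any normed space, the radial retraction onto a ball is $2$-Lipschitz. Moreover, $\|\Psi\|\le C_1L$. Hence
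\[
\|\Psi(\varepsilon)-\Psi(\varepsilon')\|\le C\Big(1+\frac tL+\min\Big\{\frac{t^2}{L^3},L\Big\}\Big).
\]
The minimum is at most the geometric mean $t/L$, which proves \eqref{coarse}.

We regard $\{-1,1\}^k\subset\R^k$ as a subset of $\ell_2$. Let $E$ be a maximal subset of the cube whose distinct points are at distance at least $L$, and let $f=\Psi|_E$. By \eqref{coarse}, $f$ is $(2C_2/L)$-Lipschitz.

Let $K>\e(\ell_2;\M_{M,N})$. Then $f$ has a $(2KC_2/L)$-Lipschitz extension $F$. This extension has two properties.

\begin{itemize}
\item On the cube, $\|F-\Psi\|\le2KC_2+2C_2\le4KC_2$. Indeed, every point of the cube is within distance $L$ of a point of $E$, where $F=\Psi$.
\item For neighbors $\varepsilon,\varepsilon'$, we have $\|F(\varepsilon)-F(\varepsilon')\|\le4KC_2/L$.
\end{itemize}

We apply Lemma \ref{lem-cube} with $q=1$ and $\sigma=\sqrt k=L\sqrt N$. After dividing by $\sqrt N$ and using \eqref{trunc}, we get
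\[
L\le\frac L2+4KC_2+2KC_2 .
\]
Thus $K\ge L/(12C_2)$, and Theorem \ref{thm1} follows.
\end{proof}

\section{Proof of the Extension Theorem for Nets}

We now prove Theorem \ref{thm2}. To avoid logarithmic losses, we work with matrices of higher rank. Put $c_0=1/340$.

\begin{lem}\label{lem-gauss}
For all integers $1\le q\le k$, there are real $k\times k$ matrices $A_1,\ldots,A_k$ of rank at most $q$ such that
\begin{equation}\label{g1}
\Big\|\sum_ia_iA_i\Big\|\le\|a\|_\infty+\sqrt{q/k}\;|a|\quad\text{for all }a\in\R^k,
\end{equation}
and
\begin{equation}\label{g2}
\sum_i\|A_i\|_{\HS}^2\ge c_0^2\,qk .
\end{equation}
\end{lem}

\begin{proof}
Write $\|a\|_*$ for the right side of \eqref{g1}; it is a norm on $\R^k$. Fix test sets $\Sigma$ for $|\cdot|$ and $\Sigma_*$ for $\|\cdot\|_*$.

For $1\le i\le k$, let $U_i$ be a $k\times q$ matrix and $V_i$ a $q\times k$ matrix. We take all their entries to be independent centered Gaussian variables of variance $1/k$. We will show that $A_i=U_iV_i/240$ works with positive probability.

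Fix $x\in\Sigma$. The variables $\xi_i=k|V_ix|^2$ are independent, and each is chi-squared with $q$ degrees of freedom. Since $\E e^{\xi_i/4}=2^{q/2}$, we have
\[
\E\,e^{(\xi_i-2q)_+/4}\le1+(2/e)^{q/2}\le2 .
\]
Hence, outside an event of probability at most $(10e^{-8})^k<0.004$, we have $\sum_i(\xi_i-2q)_+\le32k$ for every $x\in\Sigma$. In that case,
\begin{equation}\label{g3}
\sum_ia_i^2|V_ix|^2\le\frac{2q}{k}|a|^2+32\|a\|_\infty^2\le36\|a\|_*^2
\qquad(a\in\R^k,\ x\in\Sigma).
\end{equation}

Condition on matrices $V_i$ satisfying \eqref{g3}. For $a\in\Sigma_*$ and $x,y\in\Sigma$, the variable
\[
\sum_ia_i\langle U_iV_ix,y\rangle
\]
is a centered Gaussian of variance at most $36/k$. The probability that one of these variables exceeds $30$ in absolute value is at most $2\cdot125^ke^{-25k/2}<0.001$. If none does, we pass from the test sets to the spheres, one variable at a time, and obtain
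\[
\Big\|\sum_ia_iU_iV_i\Big\|\le240\|a\|_* .
\]
Thus \eqref{g1} fails with probability less than $0.005$.

It remains to consider $W=\sum_i\|U_iV_i\|_{\HS}^2$. Each entry $\zeta$ of $U_iV_i$ satisfies
\[
\E\zeta^2=\frac q{k^2},\qquad \E\zeta^4=\frac{3q(q+2)}{k^4}\le9(\E\zeta^2)^2 .
\]
So $\E W=qk$, and Minkowski's inequality gives $\E W^2\le9(\E W)^2$. By the Paley-Zygmund inequality, $W\ge qk/2$ with probability at least $1/36$. This implies \eqref{g2}, because $240\sqrt2<340$.

Since $1/36>0.005$, some choice of the matrices satisfies both \eqref{g1} and \eqref{g2}.
\end{proof}

\begin{lem}\label{lem-map}
For all integers $1\le q\le k$, there is a map $\Phi=\Phi_{k,q}:\R^k\to\M_k$ with the following properties.
\begin{enumerate}
\item[(a)] For all $x,y\in\R^k$, we have $\|\Phi(x)\|\le1+\sqrt q$ and
\[
\|\Phi(x)-\Phi(y)\|\le2+\sqrt q\,\min\big\{|x-y|/\sqrt k,\,2\big\}.
\]
\item[(b)] Suppose $F:\{-1,1\}^k\to\M_k$ satisfies $\|F-\Phi\|\le D$ on the cube, and $\|F(\varepsilon)-F(\varepsilon')\|\le\eta$ for all neighbors. Then
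\[
c_0\le\frac D{\sqrt q}+\frac\eta2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta(s)=\max\{-1,\min\{s,1\}\}$. With $A_i$ as in Lemma \ref{lem-gauss}, define
\[
\Phi(x)=\sum_i\theta(x_i)A_i .
\]
The function $\theta$ is $1$-Lipschitz and bounded by $1$, so (a) follows from \eqref{g1}. On the cube, $\Phi(\varepsilon)=\sum\varepsilon_iA_i$. Hence (b) follows from \eqref{g2} and Lemma \ref{lem-cube} with $M=N=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\lambda$ and $\Lambda$ be as in \eqref{Lambda}. Note that
\[
1\le\Lambda^2=\frac{\omega(\lambda\sqrt n)}{\omega(\lambda)}\le\sqrt n .
\]

We begin with the lower bound. Compression to an $n$-dimensional subspace of $H$ is a projection of norm one from $K(H)$ or $B(H)$ onto a copy of $\M_n$. We may therefore take $Y=\M_n$.

Let $q$ be the integer part of $\Lambda^2$. Then $1\le q\le n$ and $\Lambda/\sqrt2\le\sqrt q\le\Lambda$. Define
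\[
g(x)=\omega(r)\,\Phi_{n,q}(x/\lambda)\qquad(x\in\R^n).
\]
With $t=|x-y|$, Lemma \ref{lem-map}(a), \eqref{Lambda} and \eqref{concave} give
\begin{equation}\label{gmod}
\|g(x)-g(y)\|\le2\omega(r)+\omega(\lambda\sqrt n)\min\Big\{\frac t{\lambda\sqrt n},2\Big\}
\le2\omega(r)+2\omega(t).
\end{equation}
In particular, $[g|_E]_\omega\le4$.

Let $K>\e_\omega(\R^n,E;\M_n)$, and let $G$ extend $g|_E$ with $[G]_\omega\le4K$. Every point of $\R^n$ is within distance $r$ of a point of $E$, so \eqref{gmod} yields
\[
\|G-g\|\le4K\omega(r)+4\omega(r)\le8K\omega(r)\quad\text{on }\R^n .
\]
We apply Lemma \ref{lem-map}(b) to $F(\varepsilon)=G(\lambda\varepsilon)/\omega(r)$. We may take $D=8K$ and
\[
\eta=\frac{4K\omega(2\lambda)}{\omega(r)}\le\frac{8K}\Lambda .
\]
Therefore $c_0\le(8\sqrt2+4)K/\Lambda\le16K/\Lambda$. This proves the lower bound with $c=c_0/16$.

For the upper bound, let $Y$ be any Banach space, and let $f:E\to Y$ satisfy $[f]_\omega\le1$. The set $E$ is countable and locally finite. Let $h(x)$ be the value of $f$ at the point of $E$ nearest to $x$, with ties broken by a fixed enumeration of $E$. Then $h$ is Borel and countably valued, and
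\begin{equation}\label{hmod}
\|h(x)-h(y)\|\le\omega(|x-y|)+2\omega(r).
\end{equation}
Let $Z$ be a standard Gaussian vector in $\R^n$, and put $G(x)=\E\,h(x+\lambda Z)$. We will check the following.

\begin{itemize}
\item $\|G(p)-f(p)\|\le2\Lambda\omega(r)$ for all $p\in E$.
\item $[G]_\omega\le4\Lambda$.
\end{itemize}

For the first assertion, Jensen's inequality gives
\[
\|G(p)-f(p)\|\le\E\,\omega(\lambda|Z|+r)\le\omega(\lambda\sqrt n)+\omega(r)\le2\Lambda\omega(r).
\]

For the second, let $t=|x-y|$. If $t\ge\lambda$, then \eqref{hmod} shows that
\[
\|G(x)-G(y)\|\le\omega(t)+2\Lambda\omega(\lambda)\le3\Lambda\omega(t).
\]
To treat $t<\lambda$, we estimate the derivative of $G$ in a unit direction $v$. Write $Z=Z'+\zeta v$, where $\zeta=\langle Z,v\rangle$ is independent of $Z'$. Differentiating the Gaussian density, we get
\[
\partial_vG(x)=\frac1\lambda\,\E\big[\zeta\,h(x+\lambda Z)\big]
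=\frac1\lambda\,\E\big[\zeta\,\big(h(x+\lambda Z)-h(x+\lambda Z')\big)\big].
\]
By \eqref{hmod},
\[
\|\partial_vG(x)\|\le\frac1\lambda\,\E\big[|\zeta|\big((1+|\zeta|)\omega(\lambda)+2\omega(r)\big)\big]
\le\frac{4\Lambda\omega(\lambda)}{\lambda}.
\]
Together with \eqref{concave}, this gives $\|G(x)-G(y)\|\le4\Lambda\omega(t)$ for $t<\lambda$. Both assertions are proven.

Finally, we correct $G$ on $E$. Put
\[
b(x)=\sum_{p\in E}\Big(1-\frac{2|x-p|}{r}\Big)_+\big(f(p)-G(p)\big).
\]
The open balls of radius $r/2$ about the points of $E$ are disjoint. Hence $b$ is bounded by $2\Lambda\omega(r)$ and is $(4\Lambda\omega(r)/r)$-Lipschitz. By \eqref{concave}, $[b]_\omega\le4\Lambda$. The map $F=G+b$ extends $f$, and $[F]_\omega\le8\Lambda$.
\end{proof}

\begin{remark}
The upper bound uses a familiar smoothing method; compare the almost extension theorem of Bourgain \cite{Bourgain} and its proof by Begun \cite{Begun}. We include the argument to show that the lower bound is sharp.
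\end{remark}

\section{Solution to Problem \ref{prob2}}

It remains to pass from matrices to operator algebras. We recall three known results.

\begin{itemize}
\item[(F1)] An irreducible representation $\pi$ of a $C^*$-algebra $\A$ on $H_\pi$ extends to a weak$^*$-continuous $*$-homomorphism $\tilde\pi$ of $\A^{**}$ onto $B(H_\pi)$. This extension maps a direct summand of $\A^{**}$ isometrically onto $B(H_\pi)$. See \cite[Chapter III]{Blackadar}.

\item[(F2)] (Local reflexivity \cite{JRZ}.) Let $Y$ be a Banach space, let $W\subset Y^{**}$ be a finite-dimensional subspace, and let $\varphi_1,\ldots,\varphi_m\in Y^*$. There is a linear map $u:W\to Y$ with $\|u\|\le2$ and $\varphi_j(uw)=w(\varphi_j)$ for all $w\in W$ and all $j$.

\item[(F3)] A von Neumann algebra whose irreducible representations all have dimension at most $N$ is isomorphic to $\bigoplus_{k=1}^N\M_k(\mathcal Z_k)$. Here each $\mathcal Z_k$ is an abelian von Neumann algebra, possibly zero. See \cite[Section IV.1.4]{Blackadar}.
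\end{itemize}

The first two have the following standard consequence.

\begin{lem}\label{lem-factor}
Suppose $\A$ has an irreducible representation of dimension at least $k$. Then there are linear maps $J:\M_k\to\A$ and $Q:\A^{**}\to\M_k$ such that $\|J\|\le2$, $\|Q\|\le1$, and $QJ$ is the identity.
\end{lem}

\begin{proof}
Let $\pi$ be the representation, let $V:\mathbb C^k\to H_\pi$ be an isometry, and put $Q(a)=V^*\tilde\pi(a)V$. By (F1), $\tilde\pi$ has a linear isometric right inverse $s$. Then $J_0(T)=s(VTV^*)$ is an isometric right inverse of $Q$.

The $k^2$ matrix entries of $Q$ are weak$^*$-continuous, so they are given by elements of $\A^*$. Apply (F2) to these functionals and to $W=J_0(\M_k)$, and set $J=uJ_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For each $j\ge1$, let $\Phi_j$ be the map of Lemma \ref{lem-map} with $k=j^4$ and $q=j^2$. Let $J_j,Q_j$ be given by Lemma \ref{lem-factor} for the same $k$. Let $P_j:\ell_2\to\R^{j^4}\subset\ell_2$ be the projection onto the first $j^4$ coordinates.

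Choose points $z_j\in\ell_2$ such that the closed balls $B(z_j,2j)$ are disjoint, and define
\[
\psi_j(x)=J_j\Phi_j\big(jP_j(x-z_j)\big),\qquad
\chi_j(x)=\min\Big\{1,\Big(2-\frac{|x-z_j|}{j}\Big)_+\Big\}.
\]
By Lemma \ref{lem-map}(a),
\[
\|\psi_j(x)\|\le4j,\qquad\|\psi_j(x)-\psi_j(y)\|\le4+2|x-y| .
\]
The function $\chi_j$ is $(1/j)$-Lipschitz, equals $1$ on $B(z_j,j)$, and vanishes outside $B(z_j,2j)$. Thus
\[
\|\chi_j(x)\psi_j(x)-\chi_j(y)\psi_j(y)\|\le4+6|x-y| .
\]
Put $g=\sum_j\chi_j\psi_j$. At each point, at most one term is nonzero. Hence $g$ takes values in $\A$, and
\begin{equation}\label{gcoarse}
\|g(x)-g(y)\|\le8+12|x-y|\qquad(x,y\in\ell_2).
\end{equation}
In particular, $f=g|_E$ is $20$-Lipschitz.

Suppose that $F:\ell_2\to\A^{**}$ is uniformly continuous and that $D_0=\sup_E\|F-f\|$ is finite. Put
\[
\Omega(t)=\sup\{\|F(x)-F(y)\|:|x-y|\le t\}.
\]
Then $\Omega(t)\to0$ as $t\to0$. By subdividing segments, we see that $\Omega(1)<\infty$. Since $E$ is a $1$-net, \eqref{gcoarse} gives
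\[
\|F-g\|\le D:=D_0+\Omega(1)+20\quad\text{on }\ell_2 .
\]

For $\varepsilon\in\{-1,1\}^{j^4}$, the point $z_j+\varepsilon/j$ lies in $B(z_j,j)$. Therefore $Q_jg(z_j+\varepsilon/j)=\Phi_j(\varepsilon)$. Applying Lemma \ref{lem-map}(b) to the map $\varepsilon\mapsto Q_jF(z_j+\varepsilon/j)$, we obtain
\[
c_0\le\frac Dj+\frac12\,\Omega\Big(\frac2j\Big)\quad\text{for every }j\ge1 .
\]
The right side tends to $0$ as $j\to\infty$. This contradiction proves Theorem \ref{thm3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Clearly (ii) implies (i). A maximal $1$-separated subset of $\ell_2$ is a $1$-net, so Theorem \ref{thm3} shows that (i) implies (iii).

Assume (iii), and write $\mathcal M$ as in (F3). Let $E$ be a nonempty subset of a metric space $(X,d)$, and let $f:E\to\mathcal M$ be $1$-Lipschitz. The real and imaginary parts of each matrix entry of $f$ are $1$-Lipschitz maps into the self-adjoint part of some $\mathcal Z_k$. Let $\phi$ be one of them.

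In the self-adjoint part of an abelian von Neumann algebra, every nonempty set that is bounded below has an infimum. For any fixed $p_0\in E$, we have
\[
\phi(p)+d(x,p)\mathbf 1\ge\phi(p_0)-d(x,p_0)\mathbf 1\qquad(p\in E,\ x\in X).
\]
So McShane's formula
\[
\tilde\phi(x)=\inf_{p\in E}\big(\phi(p)+d(x,p)\mathbf 1\big)
\]
makes sense, and $\tilde\phi=\phi$ on $E$. The triangle inequality gives $\tilde\phi(x)\le\tilde\phi(y)+d(x,y)\mathbf 1$ for all $x,y\in X$. Thus $\tilde\phi$ is $1$-Lipschitz.

The norm of a $k\times k$ matrix over $\mathcal Z_k$ is at most $k$ times the largest norm of an entry. Reassembling the entries, we obtain a $2N$-Lipschitz extension of $f$ to $X$. Hence (iii) implies (ii).
\end{proof}

\end{document}
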